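\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ti}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bu}{\mathbf u}
\newcommand{\Tc}{\Theta_{\mathrm c}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Spectral resolution of the hyperbolic deformed Ruijsenaars model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
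We diagonalize the hyperbolic deformed Ruijsenaars operators on a Hilbert space, for arbitrary numbers of particles and anti-particles. For generic parameters in an explicit range, independent of these numbers, we prove that the Hamiltonian is essentially self-adjoint and construct a unitary joint eigenfunction transform with explicit Plancherel measure. The spectrum depends on the arithmetic of the coupling constant: $a$ particles and $b$ anti-particles form a bound state exactly when $b/a$ is a convergent or an intermediate fraction of that constant. The states composed of such clusters and of single particles are complete.
\end{abstract}

\maketitle

\section{Introduction}

The Ruijsenaars systems \cite{R} are relativistic versions of the quantum Calogero--Moser--Sutherland systems. Like the latter \cite{CFV}, they have integrable deformations with two kinds of particles. These were found by Chalykh \cite{Ch} for one particle of the second kind, by Sergeev and Veselov \cite{SV} for arbitrary particle numbers $m$ and $r$, and by Atai, Halln\"as and Langmann \cite{AHL1} in the elliptic case. Feigin and Silantyev \cite{FS} constructed higher order operators in the trigonometric case, and Halln\"as, Langmann, Noumi and Rosengren \cite{HLNR} proved integrability in general. For positive coupling constant, the two kinds are interpreted as particles and anti-particles \cite{AHL2}.

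Integrability in this sense is a statement about commuting difference operators. A quantum mechanical model also requires self-adjoint operators and a description of their joint spectrum. For the undeformed hyperbolic model, this is now available. Halln\"as and Ruijsenaars constructed joint eigenfunctions and found their asymptotics \cite{HR1,HR3}, and Belousov, Derkachov, Kharchev and Khoroshkin proved duality and completeness \cite{BDKK,BK}. There are no bound states. For the deformed trigonometric model, the super-Macdonald polynomials are joint eigenfunctions \cite{SV,HLNR2}, and a Hilbert space interpretation was given in \cite{AHL2}. An integral representation of eigenfunctions was recently obtained in \cite{FN}. We are not aware of any spectral theorem for the deformed hyperbolic model with general $m$ and $r$.

In the present paper, we prove such a theorem. The result is quite unlike the undeformed one. Let $\delta$ and $\kappa$ be the two shift parameters, so that $\kappa/\delta$ is the coupling constant. Then $a$ particles and $b$ anti-particles bind if and only if $b/a$ appears in the Euclidean algorithm for $\kappa/\delta$. For instance, if $\kappa/\delta$ is the golden ratio, the bound states have
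$$(a,b)=(1,1),\ (1,2),\ (2,3),\ (3,5),\ (5,8),\ \dots.$$
Each of these infinitely many clusters behaves as a relativistic particle without internal excitations. Our main result is that the Hilbert space decomposes, with multiplicity one, according to the ways of grouping the $m+r$ particles into clusters and single particles.

The proof has three parts. We first construct a self-dual difference operator that intertwines the deformed model with two decoupled undeformed ones. Intertwiners of this kind go back to \cite{CFV,Ch}; see \cite{BC} for rational differential operators. We use it to prove a Parseval identity on a complex contour, in the spirit of \cite{CE,AHL2}. Finally, we move the contour to the real axis. Finding bound states as residues is a classical idea, see e.g.\ \cite{HO}. Here the residues have to be taken in stages, one for each step of the Euclidean algorithm. The same arithmetic governs the Takahashi--Suzuki strings of the XXZ chain \cite{TS}, and our recursion resembles Rauzy induction for an exchange of two intervals, but no results from those subjects are used.

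We do not treat the elliptic case, negative coupling, parameters violating \eqref{par} below, or time-dependent scattering theory.

\section{Main results}\label{smain}

We fix $m,r\geq 1$ and positive numbers $\alpha,\gamma,\omega$ such that
\begin{equation}\label{par}
\alpha+\gamma<\omega,\qquad \alpha,\gamma,\omega\ \text{are linearly independent over }\mathbb Q.
\end{equation}
Let
$$\delta=\ti\alpha,\qquad\kappa=\ti\gamma,\qquad\epsilon=(\delta-\kappa)/2,\qquad [x]=2\sinh(\pi x/\omega).$$
Points of $\mathbb C^m\times\mathbb C^r$ are written $z=(x;y)$ or $\zeta=(\xi;\eta)$. We use the notation $x_{ij}=x_i-x_j$, $|x|=\sum_ix_i$, $T^sf(z)=f(z+s)$ and $f^*(z)=\overline{f(\bar z)}$. \emph{Symmetric} means invariant under $S_m\times S_r$. We write $\|z\|$ for the Euclidean norm of the real part of $z$. Let $\cE$ be the space of symmetric entire functions that are $O(e^{-K\|z\|})$ for every $K$, uniformly for bounded $\im z$.

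Let $H^{(k)}=H^{(k)}_{m,r}(x+\delta/2;y-\kappa/2;\delta,\kappa)$ be the operators of \cite[\S2]{HLNR}, and let $\hat H^{(k)}$ be obtained by changing the signs of $\delta$ and $\kappa$. The first order operators $H^+=H^{(1)}$ and $H^-=\hat H^{(1)}$ are
\begin{align*}
H^\pm={}&\frac{[\kappa]}{[\delta]}\sum_{i=1}^m\prod_{j\neq i}\frac{[x_{ij}\pm\kappa]}{[x_{ij}]}\prod_{j=1}^r\frac{[x_i-y_j\mp\epsilon]}{[x_i-y_j\pm(\delta+\kappa)/2]}\,T_{x_i}^{\pm\delta}\\
&-\sum_{i=1}^r\prod_{j\neq i}\frac{[y_{ij}\mp\delta]}{[y_{ij}]}\prod_{j=1}^m\frac{[y_i-x_j\mp\epsilon]}{[y_i-x_j\mp(\delta+\kappa)/2]}\,T_{y_i}^{\mp\kappa}.
\end{align*}
Their sum is the Hamiltonian and their difference is the momentum.

Let $S$ be the double sine function with periods $\alpha$ and $\omega$. It satisfies $S(v)=2\sin(\pi v/\omega)S(v+\alpha)$, and has zeroes at $-n\alpha-n'\omega$ and poles at $(n+1)\alpha+(n'+1)\omega$, where $n,n'\geq0$. Put
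$$w_1(x)=\frac{4\sinh(\pi x/\alpha)\sinh(\pi x/\omega)}{S(\gamma+\ti x)S(\gamma-\ti x)},$$
and define $w_2$ by interchanging $\alpha$ and $\gamma$. The function $w_1$ grows like $e^{2\pi\gamma|\operatorname{Re}x|/\alpha\omega}$ in horizontal strips, and
\begin{equation}\label{wfe}
\frac{w_1(x+\delta/2)}{w_1(x-\delta/2)}=\frac{[x+\delta/2][x-\delta/2+\kappa]}{[x-\delta/2][x+\delta/2-\kappa]}.
\end{equation}
The weight function of \cite[App.\ A]{HLNR} is proportional to $W/\Theta$, where
$$W(z)=\frac1{m!\,r!}\prod_{i<j}w_1(x_{ij})\prod_{i<j}w_2(y_{ij}),\qquad
\Theta(z)=\prod_{i,j}[x_i-y_j+\epsilon][x_i-y_j-\epsilon].$$

As in \cite{AHL2}, we place the two kinds of variables on separate contours. For a function or a difference operator $A$, let $\tilde A$ be obtained by substituting $x_i\mapsto x_i+\ti\omega/2$ for all $i$. This replaces $\sinh$ by $\cosh$ in the mixed factors. The function $\Tc=(-1)^{mr}\tilde\Theta$ is positive on $\R^{m+r}$. Our Hilbert space $\cH$ consists of the symmetric functions in $L^2(\R^{m+r},W/\Tc)$.

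Next, we describe the spectrum. For $u=(a,b)\in\mathbb Z^2$, let
$$\ell_u=a\gamma-b\alpha.$$
Starting from the pair $(u,v)=((1,0),(0,1))$, repeatedly replace $u$ by $u+v$ if $\ell_{u+v}>0$, and $v$ by $u+v$ otherwise. The vectors that appear are called \emph{admissible types}. At each stage, $\ell_u>0>\ell_v$ and $u,v$ is a basis of $\mathbb Z^2$. The fractions $b/a$ obtained are $0/1$, $1/0$ and the convergents and intermediate fractions of $\gamma/\alpha$.

We view $\xi_i$ as an arrow from $\xi_i-\kappa/2$ to $\xi_i+\kappa/2$, called an \emph{$A$-link}, and $\eta_j$ as an arrow from $\eta_j+\delta/2$ to $\eta_j-\delta/2$, called a \emph{$B$-link}. A \emph{chain} of type $u=(a,b)$ with centre $\theta$ is a path from $\theta-\ti\ell_u/2$ to $\theta+\ti\ell_u/2$ formed by $a$ $A$-links and $b$ $B$-links. It is \emph{standard} if its links starting at height (imaginary part) at most $(\alpha-\gamma)/2$ are precisely its $A$-links.

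A \emph{channel} is an unordered list $\bu=(u_1,\dots,u_n)$ of admissible types with sum $(m,r)$. For $\theta\in\R^n$, let $\zeta_\bu(\theta)$ be the point, defined up to permutation, whose links form standard chains of types $u_i$ with centres $\theta_i$. Its existence is shown in \S\ref{sres}. Let
\begin{equation}\label{G}
G(\zeta)=\prod_{i<j}g_{1}(\xi_{ij})\prod_{i<j}g_{2}(\eta_{ij})\prod_{i,j}g_{3}(\xi_i-\eta_j),
\end{equation}
where
$$g_1(x)=\frac{x^2+\gamma^2}{x^2}w_1(x),\qquad g_2(x)=\frac{x^2+\alpha^2}{x^2}w_2(x),$$
$$g_3(x)=\frac{4x^2+(\alpha-\gamma)^2}{4x^2+(\alpha+\gamma)^2}\cdot\frac1{[x+\epsilon][x-\epsilon]}.$$
Writing $n_u$ for the multiplicity of $u$ in $\bu$, we define
$$d\nu_\bu=\frac{(2\pi\gamma)^m(2\pi\alpha)^r}{\prod_un_u!}\,G(\zeta_\bu(\theta))\prod_{i<j}c_{ij}\prod_{i=1}^n\frac{d\theta_i}{2\pi|\ell_{u_i}|},\qquad
c_{ij}=\frac{4\theta_{ij}^2+(\ell_{u_i}-\ell_{u_j})^2}{4\theta_{ij}^2+(\ell_{u_i}+\ell_{u_j})^2}.$$
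We will see that $G(\zeta_\bu(\theta))>0$. Let $\cK_\bu\subset L^2(\R^n,\nu_\bu)$ consist of the functions invariant under permutations of centres of equal type, and let $\cK=\bigoplus_\bu\cK_\bu$.

The eigenvalues are expressed through the deformed power sums
$$P_k(\zeta)=\frac{[k\kappa]}{[k\delta]}\sum_{i=1}^me^{2\pi k\xi_i/\omega}-\sum_{j=1}^re^{2\pi k\eta_j/\omega},\qquad k\in\mathbb Z\setminus\{0\}.$$
These telescope along chains:
\begin{equation}\label{ev}
P_k(\zeta_\bu(\theta))=\sum_{i=1}^n\frac{\sin(\pi k\ell_{u_i}/\omega)}{\sin(\pi k\alpha/\omega)}\,e^{2\pi k\theta_i/\omega}.
\end{equation}
Define $h_k$ by $\sum_kh_kT^k=\exp\sum_{k\geq1}P_kT^k/k$, and $\hat h_k$ in the same way from the $P_{-k}$. They act on $\cK$ by multiplication.

\begin{theorem}\label{t1}
There is a unitary operator $\cU:\cH\to\cK$ such that, for each $k$,
$$\cU\,\widetilde{H^{(k)}}f=h_k\,\cU f,\qquad \cU\,\widetilde{\hat H^{(k)}}f=\hat h_k\,\cU f$$
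for all $f$ in a subspace of $\cE$ that is dense in $\cH$. The joint spectrum of the multiplication operators $h_k$ is simple.
\end{theorem}

The operator is given on a dense subspace by $(\cU f)_\bu=(\cF f)\circ\zeta_\bu$, with $\cF$ as in \eqref{FG}. The remaining two families of operators in \cite{HLNR} are polynomials in the two above, so they are diagonalized as well. The next result shows that the dynamics does not depend on a choice of self-adjoint extension.

\begin{theorem}\label{t2}
For real $c_\pm$, the operator $c_+\tilde H^++c_-\tilde H^-$ is essentially self-adjoint on $\cE$. Its closure is $\cU^{-1}(c_+P_1+c_-P_{-1})\,\cU$.
\end{theorem}

Thus, a chain of type $u$ is a particle with signed mass $\sin(\pi\ell_u/\omega)/\sin(\pi\alpha/\omega)$. The bound states are the eigenvectors of the squared mass $\cU^{-1}P_1P_{-1}\,\cU$.

\begin{corollary}\label{cb}
The squared mass has an eigenvalue if and only if $(m,r)$ is admissible. In that case, the only eigenvalue is
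$$\frac{\sin^2\big(\pi(m\gamma-r\alpha)/\omega\big)}{\sin^2(\pi\alpha/\omega)},$$
and the eigenspace consists of the functions $F(|x|/\alpha-|y|/\gamma)$ with $F\in L^2(\R)$. The rest of the spectrum is absolutely continuous.
\end{corollary}

\section{Intertwining operator}\label{sint}

Let $q=e^{2\pi\delta/\omega}$, $t=e^{2\pi\kappa/\omega}$, $X_i=e^{2\pi x_i/\omega}$ and $Y_j=e^{2\pi y_j/\omega}$. In this section, we treat $q^{1/4}$ and $t^{1/4}$ as indeterminates, inverted by $*$. Constants are rational functions of them. We call a constant \emph{regular} if it is finite whenever \eqref{par} holds. Note that \eqref{par} gives $q^at^b\neq1$ for rational $(a,b)\neq(0,0)$.

Let $\cR$ be the algebra of symmetric Laurent polynomials in $X$ and $Y$, with the square roots of $\prod X_i$ and $\prod Y_j$ adjoined. Let $Q\subset\cR$ be generated by $P_1,P_2,\dots$. The undeformed operators define a homomorphism $f\mapsto M_f$ on $\cR$, where
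$$M_{e_k(X)}=\sum_{|I|=k}\prod_{i\in I,\,j\notin I}\frac{[x_{ij}+\kappa]}{[x_{ij}]}\,T_x^{\delta I},\qquad
M_{e_k(Y)}=\sum_{|I|=k}\prod_{i\in I,\,j\notin I}\frac{[y_{ij}-\delta]}{[y_{ij}]}\,T_y^{-\kappa I}.$$
We write shifts as $s=(\delta\sigma;-\kappa\tau)$ and define formal adjoints by $(aT^s)^\dagger=W^{-1}T^sa^*W$. It follows from \eqref{wfe} that
\begin{equation}\label{adj}
M_f^\dagger=M_{f^*},\qquad (H^\pm)^\dagger=\Theta^{-1}H^\pm\Theta.
\end{equation}

The \emph{walls} are the hypersurfaces $[x_{ij}+n\delta]=0$ and $[y_{ij}+n\kappa]=0$, where $n\in\mathbb Z$. A function is \emph{quasi-invariant} if it is unchanged by the substitution
\begin{equation}\label{ex}
(x_i,y_j)=(v+\delta/2,v+\kappa/2)\ \longmapsto\ (v-\delta/2,v-\kappa/2),
\end{equation}
for all $v$ and all values of the other variables. This substitution exchanges two consecutive links $AB$ for $BA$. The $P_k$ are quasi-invariant.

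A \emph{word} is a product of operators $f$ and $M_f$ with $f\in\cR$. Its \emph{dual} is obtained by reversing the order and interchanging $f$ with $M_f$.

\begin{proposition}\label{pd}
There is a symmetric difference operator $\cD=\sum_sB_sT^s$, with
\begin{equation}\label{supp}
\sigma_i+r/2\in\{0,\dots,r\},\qquad\tau_j+m/2\in\{0,\dots,m\},\qquad|\sigma|+|\tau|=0,
\end{equation}
where each $B_s$ is $f_0=\prod X_i^{r/2}\prod Y_j^{m/2}$ times a rational function of $X$ and $Y$, such that:
\begin{enumerate}
\item[(a)] $H^{(k)}\cD=\cD M_{h_k}$ and $\hat H^{(k)}\cD=\cD M_{\hat h_k}$.
\item[(b)] For $s_0=(r\delta/2;m\kappa/2)$, we have $B_{s_0}=\prod_{i,j}[x_i-y_j-\epsilon]$.
\item[(c)] $\cD^\dagger\Theta^{-1}\cD=M_\Theta$.
\item[(d)] The coefficients of $\cD$, and of $\cD^\dagger\Theta^{-1}p\,\cD$ for any monomial $p$ in $P_1,P_2,\dots$, are elements of $\cR$ with regular coefficients divided by a product of distinct equations of walls.
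\item[(e)] $B_s$ vanishes on $x_{ij}=\kappa+n\delta$ for $0\leq n<\sigma_j-\sigma_i$, and on $y_{ij}=-\delta-n\kappa$ for $0\leq n<\tau_j-\tau_i$.
\item[(f)] $\cD F$ is quasi-invariant for every symmetric holomorphic function $F$.
\item[(g)] For some non-zero $f\in\cR$, the operator $f\cD$ is a linear combination of words, and $\cD M_f$ is the same combination of the dual words.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: self-dual polynomials.} Let $\rho=((n-1)/2,\dots,(1-n)/2)$ in $n$ variables. For weakly decreasing $\mu$ and $\nu$, each with all entries integral or all entries half-integral, put
$$\zeta_{\mu\nu}=(\delta\mu+\kappa\rho;\,-\kappa\nu-\delta\rho).$$
For $\zeta=\zeta_{\mu\nu}$, let $\psi^0_\zeta$ be the product of Macdonald polynomials $\mathsf P_\mu(X;q,t)\mathsf P_\nu(Y;t,q)$, normalized to be $1$ at $\zeta_{00}$. By \cite[VI (4.15), (6.6)]{M},
\begin{equation}\label{d0}
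M_f\psi^0_\zeta=f(\zeta)\psi^0_\zeta,\qquad\psi^0_\zeta(\zeta')=\psi^0_{\zeta'}(\zeta).
\end{equation}
Let $\Gamma$ be the set of $\zeta_{\mu\nu}$ such that $\mu-r/2$ and $\nu-m/2$ are partitions. It is Zariski dense and avoids the walls. The $\psi^0_\zeta$ with $\zeta\in\Gamma$ form a basis of the space $V$ of symmetric polynomials in $X,Y$ multiplied by $f_0$.

The relations $\lambda_i=\mu_i+r/2$ and $\lambda'_j=\nu_j+m/2$ identify $\Gamma$ with the partitions $\lambda\supset(r^m)$ such that $\lambda_{m+1}\leq r$. The super-Macdonald polynomial $\mathsf{SP}_\lambda\in Q$ is the image of the Macdonald function $\mathsf P_\lambda$ under $p_k\mapsto[k\delta]P_k/[k\kappa]$. It vanishes if $\lambda_{m+1}>r$. The $\mathsf{SP}_\lambda$ are joint eigenfunctions of the operators $H^{(k)}$ \cite{SV,HLNR2}. They are invariant under inversion of $q$ and $t$, so they are also eigenfunctions of the $\hat H^{(k)}$. For $\lambda$ corresponding to $\zeta\in\Gamma$, the eigenvalues, which can be read off from the leading term, are $h_k(\zeta)$ and $\hat h_k(\zeta)$.

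Write $\langle a\rangle=a^{1/2}-a^{-1/2}$, and define specializations of symmetric functions by
$$\langle t^k\rangle\,\varepsilon_\lambda(p_k)=\langle U^k\rangle+\langle q^k\rangle\langle t^k\rangle U^{k/2}\sum_{(i,j)\in\lambda}q^{k(j-1/2)}t^{k(1/2-i)}.$$
For $U=t^N$ with $N$ large, this is evaluation at $q^\lambda t^\rho$ in $N$ variables. Hence, Macdonald's symmetry
$$\varepsilon_{\bar\lambda}(\mathsf P_\lambda)\,\varepsilon_\emptyset(\mathsf P_{\bar\lambda})=\varepsilon_\lambda(\mathsf P_{\bar\lambda})\,\varepsilon_\emptyset(\mathsf P_\lambda)$$
holds for all $U$ and all partitions $\lambda,\bar\lambda$. We take $U=t^mq^{-r}$. Summing geometric series gives $\varepsilon_\lambda(p_k)=[k\delta]P_k(\zeta)/[k\kappa]$ when $\lambda$ corresponds to $\zeta\in\Gamma$. By \cite[VI (6.17)]{M}, $\varepsilon_\emptyset(\mathsf P_\lambda)$ is then a monomial times a quotient of non-zero factors $1-q^at^b$. Thus, $\psi_\zeta=\mathsf{SP}_\lambda/\varepsilon_\emptyset(\mathsf P_\lambda)$ has regular coefficients and
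\begin{equation}\label{d1}
\psi_\zeta(\zeta')=\psi_{\zeta'}(\zeta),\qquad\zeta,\zeta'\in\Gamma.
\end{equation}

With $Y'=-(t/q)^{1/2}Y$, the branching rule \cite[VI (7.9), (7.16)]{M} reads
$$\mathsf{SP}_\lambda=\sum_\pi\mathsf P_{\lambda/\pi}(X;q,t)\mathsf Q_{\pi'}(Y';t,q)=\sum_\pi\mathsf P_\pi(X;q,t)\mathsf Q_{\lambda'/\pi'}(Y';t,q).$$
By \cite[VI (7.15)]{M}, we have $\lambda'_j-m\leq\pi'_j\leq\lambda'_j$ in the first sum and $\lambda_i-r\leq\pi_i\leq\lambda_i$ in the second. Therefore,
\begin{equation}\label{br}
\psi_\zeta=\sum_sb_s(\zeta)\,\psi^0_{\zeta+s},
\end{equation}
where $s$ is as in \eqref{supp} and $b_s(\zeta)=0$ unless $\mu+\sigma$ and $\nu+\tau$ are weakly decreasing. The term of highest degree in $X$ is the one with $s=s_0$. It contains the leading monomial of $\mathsf P_\lambda$, so $b_{s_0}(\zeta)$ and its inverse are regular.

\emph{Step 2: construction of $\cD$.} Define a linear map on $V$ by $\cD\psi^0_\zeta=\psi_\zeta$. By \eqref{d0}--\eqref{br},
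\begin{equation}\label{pt}
(\cD F)(\zeta)=\sum_sb_s(\zeta)F(\zeta+s),\qquad F\in V,\quad\zeta\in\Gamma.
\end{equation}
We can isolate one coefficient of any difference operator $A=\sum a_sT^s$ as follows. Let $e$ be a symmetric polynomial in $X,Y$, and write $\prod_{s'\neq s}(T-e(z+s'))=\sum_jc_j(z)T^j$. Then,
\begin{equation}\label{iso}
a_s(z)f_0(z+s)\prod_{s'\neq s}\big(e(z+s)-e(z+s')\big)=\sum_jc_j(z)\,A(f_0e^j)(z).
\end{equation}
Suppose that the shifts lie in one coset of the lattice of integral $(\sigma,\tau)$. Off the walls, the points $z+s$ are inequivalent under permutations, so $e$ can be chosen to make the product non-zero. At a generic point of a wall, at most one $s'$ gives a point equivalent to $z+s$, and for generic $e$ the corresponding factor has a simple zero. Hence, $A$ is determined by its action on $V$. Moreover, if $A$ maps $V$ into $\cR$ and preserves regularity of the coefficients, then its own coefficients have the form described in (d).

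Applying \eqref{iso} to \eqref{pt} shows that $b_s$ agrees on $\Gamma$ with a function $B_s$ of this form. By Zariski density, $\cD=\sum B_sT^s$. This operator is symmetric and satisfies (a), since both statements hold on $V$. Part (e) holds for $j=i+1$ because $b_s$ vanishes on a Zariski dense subset of the hypersurface in question, and then in general by symmetry. For (f), the difference between the values of $\cD F$ at the two points in \eqref{ex} is a combination of values of $F$ at generically inequivalent points. It vanishes for $F\in V$, so all coefficients in the combination vanish.

\emph{Step 3: the extreme coefficient.} The coefficient of $T^{s_0}T_{x_i}^\delta$ in $H^+\cD=\cD M_{P_1}$ and that of $T^{s_0}T_{y_j}^\kappa$ in $H^-\cD=\cD M_{P_{-1}}$ show that $B_{s_0}/\prod[x_i-y_j-\epsilon]$ is invariant under $T_{x_i}^\delta$ and $T_{y_j}^\kappa$. It is therefore a constant, which is regular with regular inverse. We divide $\cD$ and the $\psi_\zeta$ by this constant. Then (b) holds.

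\emph{Step 4: the product formula.} Expand all coefficients in powers of the $Y_j/X_i$, and grade by the degree in $X$. Let $f_1=\prod X_i^{r/2}\prod Y_j^{-m/2}$. Since $\psi^0_{\zeta+s_0}=f_1\psi^0_\zeta$, the top component of $\cD$ is $f_1M_{B_{s_0}}$. The top component of $\Theta$ is $f_1^2$, and $B_{s_0}^*B_{s_0}=\Theta$. Hence, all components of $Z=\cD^\dagger\Theta^{-1}\cD-M_\Theta$ have negative degree. By (a) and \eqref{adj}, they commute with $M_{P_1}$.

Suppose that a component is non-zero, and expand it further in the region $X_1\gg\dots\gg X_m$, $Y_1\gg\dots\gg Y_r$. Its lexicographically leading term is a non-constant monomial times a difference operator with constant coefficients. This term must commute with the leading term of $M_{P_1}$, which is a linear combination of all $T_{x_i}^\delta$ and $T_{y_j}^{-\kappa}$ with non-zero constant coefficients. That is impossible, which proves (c).

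By the Pieri rule, $p\psi_\zeta$ is a combination of the $\psi_{\zeta'}$ with $\zeta'\in\Gamma$. Thus, (c) shows that $\cD^\dagger\Theta^{-1}p\,\cD$ maps $V$ into $V$, with regular matrix elements. This completes the proof of (d).

\emph{Step 5: self-duality.} The commutator of $M_{e_1(X)}$ with $\sum_iX_i^n$ is obtained from $M_{e_1(X)}$ by multiplying its $i$th term by $(q^n-1)X_i^n$. Inverting a Vandermonde matrix, we can write $T_{x_i}^\delta$ as a combination of words with rational functions as left coefficients. The same holds for $T_{y_j}^{-\kappa}$, then inductively for every shift in \eqref{supp}, and so for $\cD$. Averaging over $S_m\times S_r$ and clearing denominators gives $f\cD=A$, a linear combination of words.

Let $A'$ be the dual combination. By \eqref{d0}, we have $M_g^\zeta\psi^0_\zeta(z)=g(z)\psi^0_\zeta(z)$ when the gaps in $\mu$ and $\nu$ are large. Here the superscript shows on which variables the operator acts. For such $\zeta$, using \eqref{br},
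$$(A')^\zeta\psi^0_\zeta(z)=A^z\psi^0_\zeta(z)=f(z)\psi_\zeta(z)=(\cD M_f)^\zeta\psi^0_\zeta(z).$$
Since the functions $\psi^0_{\zeta+s}$ are linearly independent, $A'=\cD M_f$.
\end{proof}

\section{The undeformed transform}\label{sund}

Let
$$\Omega=\{z;\ |\im x_{ij}|<\omega+\alpha-\gamma,\ |\im y_{ij}|<\omega+\gamma-\alpha\ \text{for all }i,j\}.$$
We need the following results from \cite{HR1,BDKK,BK}; the normalization is explained in Appendix \ref{app}. For $\omega>\alpha+\gamma$, there is a function $\Psi_0(z,\zeta)=\Psi_0(\zeta,z)$, symmetric in each argument, with these properties.
\begin{enumerate}
\item[(i)] For real $\zeta$, it is holomorphic in $z\in\Omega$ and bounded by $Ce^{C(\|z\|+\|\zeta\|)}$, locally uniformly in $\im z$. It continues holomorphically in $\omega$ near the real half-line, with locally uniform bounds.
\item[(ii)] Adding $a$ to all $x_i$ and $b$ to all $y_j$ multiplies it by $e^{2\pi\ti(b|\eta|/\gamma-a|\xi|/\alpha)/\omega}$.
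\item[(iii)] $M_f^z\Psi_0=f(\zeta)\Psi_0$ for $f=e_k(X)$ and $f=e_k(Y)$.
\item[(iv)] The transform $\cF_0f(\zeta)=\int_{\R^{m+r}}\Psi_0^*(z,\zeta)f(z)W(z)\,dz$ is unitary on the symmetric functions in $L^2(\R^{m+r},W)$. Its inverse has the kernel $\Psi_0$.
\end{enumerate}

To avoid the poles of our operators, we use test functions with many zeroes. For a positive integer $R$, let
$$\Pi_R=\prod_{|n|\leq R}\Big(\prod_{i\neq j}[x_{ij}+n\delta]\prod_{i\neq j}[y_{ij}+n\kappa]\Big)^R.$$
Let $\Pi'_R$ be the product of the $R$th powers of all factors $[x_{ij}+a]$, $[y_{ij}+a]$ with $i\neq j$ and all factors $[x_i-y_j+\ti\omega/2+a]$, where $a=n\delta+n'\kappa$ and $n,n'\in\frac12\mathbb Z\cap[-R,R]$. For given $R'$, a symmetric difference operator with poles only on the walls maps $\Pi_R\cE$ into $\Pi_{R'}\cE$ when $R$ is large. The analogous statement holds for $\Pi'_R$ and the larger set of poles. The space $\Pi'_R\cE$ is dense in $\cH$, since $\cE$ contains the symmetrized Gaussians $e^{-z\cdot z+a\cdot z}$.

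\begin{lemma}\label{ltest}
Fix $g\in\cR$ and $K>0$. If $R$ is large and $f\in\Pi_R\cE$, then $\cF_0f$ is holomorphic in $\Omega$, satisfies $\cF_0M_gf=g\,\cF_0f$, and is $O(e^{-K\|\zeta\|})$ locally uniformly in $\im\zeta$. The same holomorphy and decay hold for $\cF_0^{-1}f$. For $\omega$ near a compact subset of $(\alpha+\gamma,\infty)$, one can choose $R$ and the bounds uniformly.
\end{lemma}

\begin{proof}
Holomorphy and an exponential bound follow from (i) and self-duality. The product of $W$ with a coefficient of $M_{e_k(X)}$ or $M_{e_k(Y)}$ has no poles between $\R^{m+r}$ and the oppositely shifted contour. Shifting contours and using (ii) and (iii) gives $\cF_0M_gf=g\,\cF_0f$ for generators $g$, and then in general. Thus, $g\,\cF_0f$ satisfies a bound with a fixed exponent for all $g$ up to any prescribed degree. The decay follows, since the roots of a polynomial are bounded in terms of its coefficients. For $\cF_0^{-1}$, apply $*$.
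\end{proof}

From now on, $R$ is taken large enough for all the operations involved.

\section{Parseval identities}

Let $\chi(\zeta)=e^{\pi|\xi|/\alpha}$. We introduce two modifications of $\cD$:
$$D_1=\tilde\cD,\qquad D_2F=(\chi^{-1}\cD\chi F^*)^*.$$
The first will act in $z$ and the second in $\zeta$. Both the substitution $x\mapsto x+\ti\omega$ and conjugation by $\chi^2$ multiply $\cD$ by $(-1)^{mr}$. Moreover, $\chi^{-1}M_\Theta\chi=M_{\tilde\Theta}$, and $\Tc$ is real and even. Hence, Proposition \ref{pd}(c) gives
\begin{equation}\label{DD}
D_1^\dagger\Tc^{-1}D_1=M_\Theta,\qquad D_2^\dagger\Theta^{-1}D_2=M_{\Tc}.
\end{equation}

We call a function \emph{skew} if it changes sign under \eqref{ex}. Since $\chi$ is skew, so is $D_2F$ for any symmetric holomorphic $F$. Let $\cN$ be the span of the functions $pD_2\phi_0$, where $p\in Q$ and $\phi_0\in\Pi_R\cE$. Its elements are skew and belong to $\cE$. By Proposition \ref{pd}(d), $D_2^\dagger\Theta^{-1}$ maps $\cN$ into $\Pi_{R'}\cE$, where $R'$ tends to infinity with $R$. For $f\in\Pi'_R\cE$ and $\phi\in\cN$, we may therefore define
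\begin{equation}\label{FG}
\cF f=\cF_0\big(D_1^\dagger\Tc^{-1}f\big),\qquad\cG\phi=\cF_0^{-1}\big(D_2^\dagger\Theta^{-1}\phi\big).
\end{equation}
Both functions are holomorphic in $\Omega$, and decrease at any prescribed exponential rate for large $R$. Let $\cC$ be the contour $\im\xi_i=\alpha/2$, $\im\eta_j=-\gamma/2$, and put
$$(\phi,\phi')_\cC=\int_\cC\phi\,\phi'^*\,\frac W\Theta\,d\zeta.$$

\begin{proposition}\label{ppar}
For $f,f'\in\Pi'_R\cE$ and $\phi,\phi'\in\cN$, the function $\cF f$ is skew and
\begin{equation}\label{three}
\langle f,f'\rangle_\cH=(\cF f,\cF f')_\cC,\qquad
\langle f,\cG\phi\rangle_\cH=(\cF f,\phi)_\cC,\qquad
\langle\cG\phi',\cG\phi\rangle_\cH=(\phi',\phi)_\cC.
\end{equation}
\end{proposition}

\begin{proof}
We keep $\alpha$ and $\gamma$ fixed and vary $\omega$. Since $\gamma/\alpha$ is irrational, the constants from \S\ref{sint} are meromorphic functions of $\omega$. We first assume that $\omega$ is not one of their poles and is large, in a way that depends only on $\alpha$, $\gamma$, $m$ and $r$. We replace $\cC$ by the contour $\cC'$ given by $\im\xi_i=\omega/2$, $\im\eta_j=0$, which crosses no poles. All the shifts below are then small compared with $\omega$. They stay within $\Omega$, and they keep $\cC'$ away from the zeroes of $\Theta$ and $\R^{m+r}$ away from those of $\Tc$.

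By the flat tube theorem \cite{E}, a function that continues holomorphically to a convex tube in either argument when the other is real, with exponential bounds, continues to the tube over the convex hull of the two bases. Thus, $\Psi_0$ is jointly holomorphic in a tube of width proportional to $\omega$. There, a word acting in $z$ and its dual acting in $\zeta$ give the same result on $\Psi_0$. By Proposition \ref{pd}(g), $\cD^z\Psi_0=\cD^\zeta\Psi_0$. By (ii), this can be written
\begin{equation}\label{ker}
(D_1^z\Psi_0)^*=D_2^\zeta\Psi_0^*.
\end{equation}

The function $WB_s$ is holomorphic on the tube between $\R^{m+r}$ and $\R^{m+r}-s$. Indeed, the simple poles of $B_s$ are zeroes of $W$, and the poles of $W$ in this tube are zeroes of $B_s$ by Proposition \ref{pd}(e). Shifting the contour in each term gives
\begin{equation}\label{ibp}
\int(D_jF)\,F'^*\,W=\int F\,(D_j^\dagger F')^*\,W,\qquad j=1,2.
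\end{equation}
This holds on $\R^{m+r}$, on $\cC'$ and on its conjugate, provided that $F$ and $F'^*$ are holomorphic on the contours swept out and their product decreases fast enough.

By \eqref{ker} and \eqref{ibp},
\begin{equation}\label{alt}
\cF f=D_2\,\cF_0(f/\Tc).
\end{equation}
In particular, $\cF f$ is skew. Applying \eqref{ibp} on $\cC'$ and then moving to the real contour gives
\begin{equation}\label{mid}
(\cF f,\phi)_\cC=\int_{\R^{m+r}}\cF_0(f/\Tc)\,(D_2^\dagger\Theta^{-1}\phi)^*\,W=\langle f,\cG\phi\rangle_\cH.
\end{equation}
This is the second identity in \eqref{three}. The computation also applies with $\phi=\cF f'$. In that case, \eqref{DD}, \eqref{alt} and the eigenvalue equations in $\zeta$ give
$$D_2^\dagger\Theta^{-1}\phi=M_{\Tc}\cF_0(f'/\Tc)=\cF_0f'.$$
This proves the first identity.

For the third identity, we move the integral defining $\cG\phi'$ to $\cC'$ and use \eqref{ibp} and \eqref{ker}. We obtain
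$$\cG\phi'=D_1\int_{\cC'}\Psi_0(\,\cdot\,,\zeta)\,\phi'(\zeta)\,\frac{W(\zeta)}{\Theta(\zeta)}\,d\zeta.$$
By \eqref{DD}, $D_1^\dagger\Tc^{-1}\cG\phi'=\cF_0^{-1}\phi'$, that is, $\cF\cG\phi'=\phi'$. Equations \eqref{alt} and \eqref{mid} remain valid for $f=\cG\phi'$. Indeed, this function is holomorphic in $\Omega$ and decreases fast enough, and $\phi\in\cE$ compensates for any exponential growth of $\cF_0(f/\Tc)$. This proves the third identity.

It remains to remove the assumption on $\omega$. Choose a compact interval in $(\alpha+\gamma,\infty)$ containing the given $\omega$ and an interval of large values, and choose $R$ uniformly for it. Fix the elements of $\cE$ and the polynomials in the $P_k$ from which $f,f',\phi,\phi'$ are built, and let $\Pi_R$, $\Pi'_R$ and the operators vary with $\omega$. For $\omega>\alpha+\gamma$, the function $\Theta$ has no zeroes on $\cC$ and $\Tc$ has no real zeroes. By Lemma \ref{ltest}, all members of \eqref{three}, as well as the values of $\cF f$, continue meromorphically in $\omega$ to a neighbourhood of the interval. By Proposition \ref{pd}(d), they are holomorphic at the given value. The result follows by analytic continuation.
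\end{proof}

\section{Residue calculus}\label{sres}

We write $\phi_\bu=\phi\circ\zeta_\bu$.

\begin{proposition}\label{pres}
We have $G(\zeta_\bu(\theta))>0$ for real $\theta$. If $\phi$ and $\phi'$ are symmetric, skew, holomorphic in $\Omega$ and decrease at a sufficiently large exponential rate, then
$$(\phi,\phi')_\cC=\sum_\bu\int_{\R^n}\phi_\bu\,\overline{\phi'_\bu}\,d\nu_\bu.$$
\end{proposition}

\begin{proof}
\emph{Step 1: factorization.} If the $i$th chain starts at $S_i$ and ends at $E_i$, then
$$c_{ij}=\frac{(S_i-S_j)(E_i-E_j)}{(S_i-E_j)(E_i-S_j)}.$$
This is multiplicative under concatenation of chains. Its poles occur when one chain ends where the other starts. Regarding each link as a chain, we have
$$m!\,r!\,W/\Theta=G\prod_{i<j}c_{ij}.$$
By \eqref{par} and the location of the zeroes and poles of $S$, the functions $g_1$, $g_2$ and $g_3$ are holomorphic and non-zero in the strips
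\begin{equation}\label{strips}
|\im x|<\alpha,\qquad|\im x|<\gamma,\qquad|\im x|<(\alpha+\gamma)/2,
\end{equation}
respectively. They are even, real on the real axis and positive at the origin.

The function $G$ is quasi-invariant. Indeed, \eqref{wfe} says that
$$\frac{w_1(x+\delta/2)}{[x+\kappa/2+\epsilon][x+\kappa/2-\epsilon]}=\frac{w_1(x-\delta/2)}{[x-\kappa/2+\epsilon][x-\kappa/2-\epsilon]}.$$
Thus, the factors of $W/\Theta$ connecting a pair $AB$ with a further $A$-link are unchanged by \eqref{ex}. The same is true for a further $B$-link, by symmetry, and for the corresponding factors $c_{ij}$, by multiplicativity. The remaining factor $g_3(\pm\epsilon)$ is even. Hence, $J=G\phi\phi'^*$ is quasi-invariant.

\emph{Step 2: restriction to chains.} Let $\Sigma$ be the strip $|\im v|<(\alpha+\gamma)/2$. Consider any type $(a,b)$ and any centre such that the two prescribed endpoints are in $\Sigma$. Follow the rule defining standard chains for $a+b$ steps from the initial point. The heights remain in $(-(\alpha+\gamma)/2,(\alpha+\gamma)/2]$, and each step adds $\gamma$ modulo $\alpha+\gamma$. We therefore arrive at the prescribed endpoint, so there is a unique standard chain. Its links satisfy
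$$-\alpha/2<\im\xi_i\leq\alpha/2,\qquad-\gamma/2<\im\eta_j\leq\gamma/2.$$
Consequently, any configuration of such chains lies in $\Omega$ and in the region given by \eqref{strips}.

For a list $\bu$ of types, let $J_\bu(\theta)$ be the value of $J$ at this configuration. The order of the links changes only when a vertex, other than the last one, passes the height $(\alpha-\gamma)/2$. The next vertex is then on the boundary of $\Sigma$, so it is not the endpoint, and the change is an exchange \eqref{ex}. By quasi-invariance, $J_\bu$ is holomorphic as long as all endpoints are in $\Sigma$. When one chain ends where another starts, $J_\bu$ restricts to the corresponding function for the concatenated chain.

\emph{Step 3: the Euclidean algorithm.} We consider integrals
\begin{equation}\label{I}
\frac1{\prod_un_u!}\int J_\bu(\theta)\prod_{i<j}c_{ij}\prod_i\frac{d\theta_i}{2\pi|\ell_{u_i}|},
\end{equation}
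where each $\theta_i$ runs over a horizontal line depending only on its type. Let $(u,v)$ be a stage of the algorithm in \S\ref{smain}, and write $\ell_u=\ell$, $\ell_v=-\ell'$ and $h=(\ell+\ell')/2$. We call $u$ and $v$ \emph{active}, and the types that have already been replaced \emph{retired}. A retired type $u'$ satisfies $|\ell_{u'}|\geq2h$. Fix a small $\varepsilon>0$. We say that \eqref{I} \emph{belongs to this stage} if all its types are active or retired, and:
\begin{itemize}
\item the chains of retired type have real centres;
\item the $u$-chains end at height $h-\varepsilon$;
\item the $v$-chains end at height $-h+\varepsilon$.
\end{itemize}
After a small move of the contour, $(\phi,\phi')_\cC$ is $(2\pi\gamma)^m(2\pi\alpha)^r$ times an integral belonging to the first stage.

We show how to pass to the next stage. Assume that $\ell'>\ell$, so that $v$ is replaced by $u+v$. The other case follows by reflection $\theta\mapsto-\theta$. First, raise all $v$-chains until their centres are real. They then start at height $\ell'/2$ and end at height $-\ell'/2$. Next, lower all $u$-chains together until they end at height $\ell'/2+\varepsilon$. Finally, lower them one at a time until they end at height $\ell'/2-\varepsilon$.

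The moving endpoints stay at heights in $(-h,h)$, so we meet no poles involving retired chains. The $u$-chains always start above the ends of the $v$-chains, since $\ell'>\ell$. Chains of equal type are displaced relative to each other by at most $2\varepsilon$. Thus, poles are met only in the last move, when a $u$-chain ends where a $v$-chain starts. These poles are simple. The factor $c_{ij}$ in question contributes
$$-2\pi\ti\cdot\frac{-\ti\ell_u\ell_v}{\ell_{u+v}}=-2\pi\,\frac{\ell\ell'}{\ell'-\ell}.$$
By Steps 1 and 2, the residue term is minus an integrand of the form \eqref{I}, with the two chains replaced by one of type $u+v$.

The new chain starts at height $\ell'/2-\ell$ and ends at height $-\ell'/2$. Hence, it causes no poles when the remaining $u$-chains are lowered, and it can afterwards be raised by $\varepsilon$. The resulting integrals belong to the stage $(u,u+v)$, for which $h=\ell'/2$. There are $\binom{n_u}k\binom{n_v}kk!$ ways to join $k$ pairs, which turns $1/(n_u!\,n_v!)$ into $1/\big((n_u-k)!\,(n_v-k)!\,k!\big)$. Thus, an integral belonging to one stage is the sum over $k$ of $(-1)^k$ times an integral belonging to the next.

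Since $\gamma/\alpha$ is irrational, all admissible types $(a,b)$ with $a\leq m$ and $b\leq r$ are retired after finitely many stages. Every channel is then obtained exactly once, since its multiplicities determine the numbers $k$ backwards from the last stage. A chain of type $(a,b)$ is the result of $a+b-1$ joins. Hence, $(\phi,\phi')_\cC$ is $(2\pi\gamma)^m(2\pi\alpha)^r$ times the sum over channels of the integrals \eqref{I} with real centres, with a sign $(-1)^{a+b-1}$ for each chain.

\emph{Step 4: signs.} Complex conjugation takes a standard chain with real centre to the chain with the same endpoints and the links in reverse order. Its vertices lie in the closure of $\Sigma$, so it differs from the standard chain by exchanges at the height $(\alpha-\gamma)/2$, all of which take place in $\Omega$. Reversal changes the number of pairs in which an $A$-link precedes a $B$-link from some $k$ to $ab-k$. The number of exchanges is therefore congruent to $ab$ modulo $2$.

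It follows that $\phi'^*(\zeta_\bu(\theta))$ equals $\overline{\phi'_\bu(\theta)}$, with a sign $(-1)^{ab}$ for each chain. The total sign for a chain is $(-1)^{(a+1)(b+1)}=1$, since $a$ and $b$ are coprime.

The same argument shows that $G(\zeta_\bu(\theta))$ is real. It is continuous and never zero. If all $\theta_i$ are equal, then all arguments in \eqref{G} are imaginary and lie in the strips \eqref{strips}, so each factor is positive. Hence, $G(\zeta_\bu(\theta))>0$ on $\R^n$.
\end{proof}

\section{Unitarity}

In this section we prove Theorem \ref{t1}. The remaining ingredient is a density result. We first note that, if the chains start at $S_i$ and end at $E_i$, then
\begin{equation}\label{rat}
\exp\sum_{k\geq1}[k\delta]P_k\frac{T^k}k=\prod_{i=1}^n\frac{1-Te^{2\pi S_i/\omega}}{1-Te^{2\pi E_i/\omega}}.
\end{equation}
For generic centres, the zeroes and poles can be paired in only one way with ratios in $q^{\mathbb Z}t^{\mathbb Z}$. Thus, the $P_k$ with $k\geq1$ determine the channel and the numbers $e^{2\pi\theta_i/\omega}$, up to permutations of equal types. Finitely many $P_k$ suffice, since \eqref{rat} has bounded degree. In particular, the joint spectrum of the $h_k$ on $\cK$ is simple.

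\begin{lemma}\label{lden}
Suppose that $e^{-K\|\theta\|}\Xi\in\cK$ for some $K$, and that $\sum_\bu\int\phi_\bu\overline{\Xi_\bu}\,d\nu_\bu=0$ for all $\phi\in\cN$. Then $\Xi=0$.
\end{lemma}

\begin{proof}
If not, choose a channel $\bu$ with $\Xi_\bu\neq0$ and with the largest possible number $n$ of chains. Elements of $\cN$ are entire and skew. Up to a sign, we may therefore evaluate them on chains ordered as $A\cdots AB\cdots B$. As the centres vary, these configurations form an affine subspace $\cL$ of dimension $n$. We define $\cL'$ in the same way for the other channels.

By \eqref{par}, none of these subspaces, nor any of their translates by shifts $-s$, is contained in a wall. We have $D_2=\sum_sa_sT^{-s}$, where $a_s$ is a non-zero constant times $B_s^*$. The function $B_{s_0}^*=\prod[\xi_i-\eta_j+\epsilon]$ does not vanish identically on $\cL$, since no $B$-link is followed by an $A$-link.

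Let $E=e^{2\pi|\xi|/\omega}$. On $\cL$, it is a monomial in the $e^{2\pi\theta_i/\omega}$ that is determined, generically, by finitely many $P_k$. Hence, $E=p'/p''$ on $\cL$ for some $p',p''\in Q$, with $p''$ not identically zero there. Write
$$\prod_{d=-mr/2}^{mr/2-1}(p''T-q^{-d}p')=\sum_jp_jT^j,\qquad p_j\in Q,$$
and consider
$$\phi=\sum_jp_jD_2(E^j\Pi_R\,\phi_1)\in\cN,\qquad\phi_1\in\cE.$$
We have $E(\zeta-s)=q^{-|\sigma|}E(\zeta)$, and $|\sigma|=mr/2$ only for $s=s_0$. Thus, on $\cL$,
$$\phi(\zeta)=b(\zeta)\,\phi_1(\zeta-s_0),$$
where $b$ is analytic, exponentially bounded and not identically zero.

Now consider all permuted copies of the subspaces $\cL'-s$, for the other channels with at most $n$ chains, together with the permuted copies of $\cL-s_0$ other than itself. None of them contains $\cL-s_0$, since the direction of such a subspace determines its channel. Choose a polynomial $g(\zeta)$ vanishing on all of them but not on $\cL-s_0$, and invariant under the permutations preserving $\cL$. Let $\phi_1$ be the symmetrization of $g(\zeta)e^{-\zeta\cdot\zeta+a\cdot\zeta}$.

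Then only the channel $\bu$ contributes to the pairing of $\phi$ with $\Xi$. We obtain
$$\int_{\R^n}b(\zeta)\,g(\zeta-s_0)\,e^{-(\zeta-s_0)\cdot(\zeta-s_0)+a\cdot\zeta}\;\overline{\Xi_\bu(\theta)}\,d\nu_\bu=0$$
for all $a\in\mathbb C^{m+r}$, where $\zeta\in\cL$ has centres $\theta$. Injectivity of the Fourier transform gives $\Xi_\bu=0$, a contradiction.
\end{proof}

By Propositions \ref{ppar} and \ref{pres}, the map $f\mapsto((\cF f)_\bu)_\bu$ extends from $\Pi'_R\cE$ to an isometry $\cU:\cH\to\cK$. It does not depend on $R$, as these subspaces are nested and dense. We identify $\phi\in\cN$ with $(\phi_\bu)_\bu\in\cK$. The second identity in \eqref{three} says that $\cU^*\phi=\cG\phi$, and the third that $\|\cU^*\phi\|=\|\phi\|$. Hence, $\cN$ lies in the range of $\cU$. By Lemma \ref{lden}, $\cU$ is unitary.

By Proposition \ref{pd}(a) and \eqref{DD},
$$D_1^\dagger\Tc^{-1}\widetilde{H^{(k)}}D_1=M_\Theta M_{h_k}=M_{h_k}D_1^\dagger\Tc^{-1}D_1.$$
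The ring of difference operators has no zero divisors, so we may cancel $D_1$ on the right. Lemma \ref{ltest} then gives $\cF\widetilde{H^{(k)}}f=h_k\cF f$ for $f\in\Pi'_R\cE$, with $R$ large depending on $k$. The same argument applies to $\hat H^{(k)}$. This proves Theorem \ref{t1}.

\section{Self-adjointness and bound states}

We turn to Theorem \ref{t2}. Let $H=c_+\tilde H^++c_-\tilde H^-$ with domain $\cE$, and let $E=c_+P_1+c_-P_{-1}$, which is real on each channel by \eqref{ev}.

The only real poles of the coefficients of $H$ are simple poles at $x_{ij}=0$ and $y_{ij}=0$, where $W$ has double zeroes. Hence, $H$ maps $\cE$ into $\cH$. To see that $H$ is symmetric, we use \eqref{adj} and shift one contour in each term. The factors involving only one kind of variables have no poles in between. For the term of $\tilde H^+$ containing $T_{x_i}^\delta$, the mixed factors, multiplied by $1/\Tc$, are up to sign
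$$\prod_j\frac1{[v_j+\epsilon][v_j+(\delta+\kappa)/2]},\qquad v_j=x_i-y_j+\ti\omega/2.$$
During the shift, $\im v_j$ runs from $\omega/2$ to $\omega/2-\alpha$. The nearest poles are at heights $(\gamma-\alpha)/2$ and $\omega-(\alpha+\gamma)/2$. They are avoided because $\alpha+\gamma<\omega$. The other terms are treated in the same way.

Let $\phi\in\cN$ and $F=\cG\phi$. The domain $\Omega$ contains all the shifted contours used by $H$, and the graph norm is bounded by an exponentially weighted supremum over these contours and $\R^{m+r}$. For large $R$, we can approximate $F$ in such a norm by elements of $\cE$. Namely, we multiply by $e^{-z\cdot z/n}$, convolve with a narrow Gaussian, and let $n\to\infty$. Hence, $F$ is in the domain of the closure $\bar H$. For $f\in\Pi'_R\cE$, Theorem \ref{t1} gives
$$\langle f,\bar HF\rangle=\langle Hf,\cU^{-1}\phi\rangle=\langle E\,\cU f,\phi\rangle=\langle f,\cU^{-1}E\phi\rangle.$$
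Thus, $\bar H$ extends the restriction of $\cU^{-1}E\,\cU$ to $\cU^{-1}\cN$.

If $\Xi\in\cK$ is orthogonal to $(E\pm\ti)\cN$, then Lemma \ref{lden} applies to $(E\mp\ti)\Xi$ and gives $\Xi=0$. Hence, $\cN$ is a core for $E$. The closed symmetric operator $\bar H$ therefore extends the self-adjoint operator $\cU^{-1}E\,\cU$, so the two coincide. This proves Theorem \ref{t2}.

\begin{proof}[Proof of Corollary \ref{cb}]
By \eqref{ev}, $P_1P_{-1}$ is a non-constant analytic function on each channel with $n\geq2$. A channel with $n=1$ exists precisely when $(m,r)$ is admissible, and there $P_1P_{-1}$ is the stated constant. It remains to identify this eigenspace.

Give the $x$-variables the weight $\gamma$ and the $y$-variables the weight $-\alpha$, and order all $m+r$ real coordinates. The asymptotics of $w_1$, $w_2$ and $\Tc$ give
$$\frac W{\Tc}\leq C\exp\Big(\frac{2\pi}{\alpha\gamma\omega}\sum\ell_{u'}\ell_{u''}\,d\Big).$$
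The sum is over the gaps between consecutive coordinates, $d$ is the size of the gap, and $u'$, $u''$ count the variables of each kind on its two sides.

We claim that $\ell_{u'}\ell_{u''}<0$. Write $(m,r)=u+v$, where $(u,v)$ is a stage of the algorithm, and let $u'=iu+jv$. Since $u'$ and $u''$ are non-zero and have non-negative entries, either $i\geq1$ and $j\leq0$, or $i\leq0$ and $j\geq1$. As $u''=(1-i)u+(1-j)v$, the claim follows.

Thus, $W/\Tc$ is integrable over the relative coordinates. Since $\ell_{(m,r)}\neq0$, the map $F\mapsto F(|x|/\alpha-|y|/\gamma)$ is a multiple of an isometry from $L^2(\R)$ into $\cH$. If $F$ is a translated Gaussian, its image is in the domain of the closure of $\tilde H^\pm$, as is seen by multiplying by $e^{-z\cdot z/n}$.

Each shift in $\tilde H^\pm$ changes the argument of $F$ by $\pm\ti$. Moreover, $H^\pm1$ is the eigenvalue for $\mathsf{SP}_\emptyset$, which is $c=[m\kappa-r\delta]/[\delta]$. Hence, $\tilde H^\pm$ acts as $c\,T^{\pm\ti}$. The translated Gaussians span a core for $T^{\pm\ti}$, so the image of $L^2(\R)$ is a reducing subspace contained in the eigenspace. On this subspace, the spectral measure of $\tilde H^+$ is equivalent to Lebesgue measure on a half-line. Since $P_1=ce^{2\pi\theta/\omega}$ has simple spectrum on the channel with $n=1$, the subspace is the whole channel.
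\end{proof}

\appendix
\section{Relation to the Halln\"as--Ruijsenaars functions}\label{app}

Let $\Psi_\lambda(x;g|\omega_1,\omega_2)$ be the $n$-variable function of \cite{HR1}, normalized as in \cite[\S3.1]{BK}. Let $S$ now have the periods $\omega_1$ and $\omega_2$, and abbreviate
$$\Psi(x,\xi;g)=\Psi_{\xi/\omega_1\omega_2}(x;g|\omega_1,\omega_2),\qquad \check g=\omega_1+\omega_2-g.$$
After rescaling, the duality and the coupling reflection symmetry of \cite{BDKK} read
$$\Psi(x,\xi;g)=\Psi(\xi,x;\check g),\qquad\Psi(x,\xi;\check g)=\Psi(x,\xi;g)\prod_{i\neq j}\frac{S(g+\ti\xi_{ij})}{S(g+\ti x_{ij})}.$$
Hence, the function
$$\Phi(x,\xi;g|\omega_1,\omega_2)=(\omega_1\omega_2)^{-n/2}\,\Psi(x,\xi;g)\prod_{i\neq j}S(g+\ti\xi_{ij})$$
is invariant under interchange of $x$ and $\xi$. It is also invariant under a simultaneous change of their signs. The function used in \S\ref{sund} is
$$\Psi_0(z,\zeta)=\Phi(-x,\xi;\gamma|\alpha,\omega)\,\Phi(y,\eta;\alpha|\gamma,\omega).$$

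Property (i) follows from the integral representation and \cite[Prop.\ 1]{BK}, where complex periods are allowed. The constants in that estimate come from the asymptotics of $S$ and are locally uniform in the periods. Properties (ii) and (iii) are the shift relation and the eigenvalue equations in \cite[\S3.1]{BK}; the latter require $g<\omega_2$, which holds for both factors. Property (iv) is \cite[Thm.\ 3]{BK}. The product included in $\Phi$ converts the spectral weight used there into the weight in position space.

\begin{thebibliography}{99}

\bibitem{AHL1} F.\ Atai, M.\ Halln\"as and E.\ Langmann, Source identities and kernel functions for deformed (quantum) Ruijsenaars models, Lett.\ Math.\ Phys.\ 104 (2014).

\bibitem{AHL2} F.\ Atai, M.\ Halln\"as and E.\ Langmann, Super-Macdonald polynomials: orthogonality and Hilbert space interpretation, Comm.\ Math.\ Phys.\ 388 (2021).

\bibitem{BDKK} N.\ Belousov, S.\ Derkachov, S.\ Kharchev and S.\ Khoroshkin, Baxter operators in Ruijsenaars hyperbolic system II, III, IV, arXiv:2303.06382, 2307.16817, 2308.07619.

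\bibitem{BK} N.\ Belousov and S.\ Khoroshkin, Ruijsenaars spectral transform, arXiv:2411.19659.

\bibitem{BC} Yu.\ Berest and O.\ Chalykh, Deformed Calogero--Moser operators and ideals of rational Cherednik algebras, Comm.\ Math.\ Phys.\ 400 (2023).

\bibitem{Ch} O.\ Chalykh, Bispectrality for the quantum Ruijsenaars model and its integrable deformation, J.\ Math.\ Phys.\ 41 (2000).

\bibitem{CE} O.\ Chalykh and P.\ Etingof, Orthogonality relations and Cherednik identities for multivariable Baker--Akhiezer functions, Adv.\ Math.\ 238 (2013).

\bibitem{CFV} O.\ Chalykh, M.\ Feigin and A.\ Veselov, New integrable generalizations of Calogero--Moser quantum problem, J.\ Math.\ Phys.\ 39 (1998).

\bibitem{E} H.\ Epstein, Some analytic properties of scattering amplitudes in quantum field theory, in Axiomatic Field Theory (Brandeis, 1965), Gordon and Breach, 1966.

\bibitem{FS} M.\ Feigin and A.\ Silantyev, Generalized Macdonald--Ruijsenaars systems, Adv.\ Math.\ 250 (2014).

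\bibitem{FN} T.\ Fujii and T.\ Nobukawa, An integral representation of eigenfunctions for the deformed Noumi--Sano operators, arXiv:2609.13837.

\bibitem{HLNR} M.\ Halln\"as, E.\ Langmann, M.\ Noumi and H.\ Rosengren, Higher order deformed elliptic Ruijsenaars operators, arXiv:2105.02536.

\bibitem{HLNR2} M.\ Halln\"as, E.\ Langmann, M.\ Noumi and H.\ Rosengren, From Kajihara's transformation formula to deformed Macdonald--Ruijsenaars and Noumi--Sano operators, Selecta Math.\ 28 (2022).

\bibitem{HR1} M.\ Halln\"as and S.\ Ruijsenaars, Joint eigenfunctions for the relativistic Calogero--Moser Hamiltonians of hyperbolic type I: First steps, arXiv:1206.3787.

\bibitem{HR3} M.\ Halln\"as and S.\ Ruijsenaars, Joint eigenfunctions for the relativistic Calogero--Moser Hamiltonians of hyperbolic type III: Factorized asymptotics, arXiv:1905.12918.

\bibitem{HO} G.\ J.\ Heckman and E.\ M.\ Opdam, Yang's system of particles and Hecke algebras, Ann.\ of Math.\ 145 (1997).

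\bibitem{M} I.\ G.\ Macdonald, Symmetric Functions and Hall Polynomials, 2nd ed., Oxford University Press, 1995.

\bibitem{R} S.\ N.\ M.\ Ruijsenaars, Complete integrability of relativistic Calogero--Moser systems and elliptic function identities, Comm.\ Math.\ Phys.\ 110 (1987).

\bibitem{SV} A.\ N.\ Sergeev and A.\ P.\ Veselov, Deformed Macdonald--Ruijsenaars operators and super Macdonald polynomials, Comm.\ Math.\ Phys.\ 288 (2009).

\bibitem{TS} M.\ Takahashi and M.\ Suzuki, One-dimensional anisotropic Heisenberg model at finite temperatures, Progr.\ Theoret.\ Phys.\ 48 (1972).

\end{thebibliography}

\end{document}
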